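# The uniqueness threshold for the porous medium equation with multiplicative space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\partial_x^2(|u|^{m-1}u)+\sigma(u)\dot W$ on an interval. Dareiotis, Gerencsér and Gess asked whether pathwise uniqueness holds for Lipschitz $\sigma$. We prove that it holds for $1<m<2$, and that it fails for every $m>2$, even for $\sigma(u)=u$. For $m=2$ we prove it when $\sigma(0)=0$ and the initial datum is nonnegative. For $\sigma(u)=|u|^\gamma$ the sharp threshold is $\gamma=(m+2)/4$.

## 1. Introduction

Let $m\ge1$, $\Psi(r)=|r|^{m-1}r$, $I=(0,1)$, $Q=(0,T)\times I$ and $H=H^{-1}(I)$. Let $\Delta$ be the Dirichlet Laplacian, with eigenfunctions $e_k=\sqrt2\sin(\pi kx)$. We consider
$$du=\Delta\Psi(u)\,dt+\sigma(u)\,dW,\qquad u(0)=u_0\in H,\tag{1}$$
where $\dot W$ is space-time white noise. Throughout we assume:

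**(G)** $\sigma$ is continuous, and $|\sigma(r)|\le C(1+|r|^\beta)$ for some $\beta<(m+1)/2$.

As in [DGG], a *solution* is an adapted continuous $H$-valued process, on some filtered probability space, that lies in $L^{m+1}(Q)$ a.s. and satisfies (1) tested against every $e_k$. Solutions may change sign. A solution is *strong* if it is adapted to $W$.

### Previous results

For $m>1$, Dareiotis, Gerencsér and Gess [DGG] proved existence. They proved pathwise uniqueness when $\sigma(r)$ is a Lipschitz function of $|r|^{(m-1)/2}r$ with a small enough constant. For $\sigma$ behaving like $|r|^\gamma$ near zero, this requires $\gamma\ge(m+1)/2$, which excludes $\sigma(u)=u$. They write that it is "reasonable to expect strong uniqueness when $\sigma$ is, say, Lipschitz continuous, which remains an open question". I know of no later improvement, and of no nonuniqueness result for $m>1$.

For $m=1$, on the line, pathwise uniqueness holds for $\gamma$-Hölder $\sigma$ when $\gamma>3/4$ (Mytnik and Perkins [MP]) and when $\gamma=3/4$ (Li, Xiong and Yang [LXY]). It fails for $\sigma=|u|^\gamma$ with $\gamma<3/4$ (Mueller, Mytnik and Perkins [MMP]). For $\gamma=1/2$ it fails even among nonnegative solutions (Li and Sun [LS]). These proofs use the linearity of the heat flow.

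### New results

For $\vartheta\in[1/2,1)$ consider the following condition, with some $L\ge1$:
$$|\sigma(r)-\sigma(s)|^2\le L|r-s|\big(|\Psi(r)-\Psi(s)|^\vartheta+|\Psi(r)-\Psi(s)|\big)\quad\text{for all }r,s.\tag{H$_\vartheta$}$$

**Theorem 1.** Assume (H$_\vartheta$) with $\vartheta>1/2$. For every $u_0\in H$, equation (1) has a pathwise unique solution, and it is strong. If two solutions have the same noise and $u_0-v_0\in L^1$, then $E\|u_t-v_t\|_1\le\|u_0-v_0\|_1$ for a.e. $t$.

**Theorem 2.** Assume (H$_{1/2}$) and $\sigma(0)=0$. For every nonnegative $u_0\in H$, equation (1) has a solution that is pathwise unique among all solutions. It is strong and nonnegative.

**Theorem 3.** Assume $\sigma(0)=0$ and $|\sigma(r)|\ge c|r|^\gamma$ near $0$, with $c>0$ and $\gamma<(m+2)/4$. Then (1) with $u_0=0$ has a solution that is nonzero with positive probability. Hence pathwise uniqueness and uniqueness in law both fail.

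**Corollary.**

(a) For Lipschitz $\sigma$, pathwise uniqueness holds for all data if $1<m<2$. If $m=2$ and $\sigma(0)=0$, it holds for nonnegative data. For every $m>2$ it fails with $\sigma(u)=u$.

(b) Let $\sigma(r)=|r|^\gamma$ or $|r|^\gamma\operatorname{sgn}r$, with $0<\gamma<(m+1)/2$. Pathwise uniqueness holds for all nonnegative data if and only if $\gamma\ge(m+2)/4$. If $\gamma>(m+2)/4$, it holds for all data.

*Proof.* Put $M=\max(|r|,|s|)$. Then
$$cM^{m-1}\le\frac{\Psi(r)-\Psi(s)}{r-s}\le mM^{m-1}.\tag{2}$$
So for $1<m\le2$, Lipschitz functions satisfy (H$_{1/m}$). The powers satisfy $|\sigma(r)-\sigma(s)|\le CM^{\gamma-1}|r-s|$. For $\gamma\ge(m+2)/4$ this gives (H$_\vartheta$) with $\vartheta=(2\gamma-1)/m$. Now apply the theorems. ∎

One borderline case is not settled here: $\vartheta=1/2$ and $m>1$, when the datum changes sign or $\sigma(0)\ne0$. Nor do we decide uniqueness among nonnegative solutions below the threshold.

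### Method

Röckner, Wu and Xie [RWX] apply Itô's formula to the shifted resolvent norms $\langle w,(\nu-\Delta)^{-1}w\rangle$ and then vary the shift $\nu$. This idea has antecedents in [BC, BRR]. For white noise a large shift has an additional use, because the Itô correction is proportional to the diagonal of the Green function, which is $O(\nu^{-1/2})$.

We combine several such norms and constrain their dual variables to a ball. The resulting functional approximates the $L^1$ norm. Its Lagrange multiplier acts as a further shift that adapts to the solution.

The two-species construction behind Theorem 3 is inspired by [MMP]. We replace their analysis of branching clusters by a Lyapunov argument.

## 2. Preliminaries

We write $\int$ for $\int_I dx$ and $\iint$ for integration over $Q$. Consider adapted processes satisfying
$$dw=(\Delta z+f)\,dt+\Sigma\,dW,\qquad w_0\in H\text{ deterministic}.\tag{3}$$
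Here $f$ is bounded and, a.s., $w\in L^{m+1}(Q)$, $z\in L^{(m+1)/m}(Q)$ and $\Sigma\in L^2(Q)$. Call $w$ *admissible* if these integrability conditions hold on $\Omega\times Q$. An admissible $w$ is $H$-continuous, with $E\sup_t\|w_t\|_H^2<\infty$ [LR, Theorem 4.2.5].

Let $\Phi\in C^2(H)$, with $D^2\Phi$ bounded and Lipschitz on bounded sets. Suppose that $w\mapsto p=D\Phi(w)\in H_0^1$ is continuous from $L^{m+1}$ to $W^{2,m+1}$, with linear growth. Then, for $H$-continuous $w$ as in (3),
$$d\Phi(w)=\int\Big(zp''+fp+\tfrac12\Sigma^2D^2\Phi(w)[\delta_x,\delta_x]\Big)dt+\int p\,\Sigma\,dW.\tag{4}$$
To see this, apply the Hilbert space Itô formula to $\Phi(\nu(\nu-\Delta)^{-1}w)$ and let $\nu\to\infty$. These operators are contractions that converge strongly to the identity on $H$ and on each $L^q$, $1\le q<\infty$.

Taking $\Phi=\|\cdot\|_H^2$ and using (G), localization and the Burkholder–Davis–Gundy inequality shows that every solution of (1) is admissible.

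We also use the Yamada–Watanabe principle [K]. Solutions given on different spaces can be realized on one filtered space with a common noise. Moreover, existence and pathwise uniqueness for a given datum imply that the solution is strong.

**Lemma 1.**

(a) Let $d\in\{1,2\}$ and $c\in\mathbb R$, and let each $\sigma_i$ satisfy (G). Let $f_i:L^1(I)^d\to L^1(I)$ be continuous with $\sup_u\|f_i(u)\|_\infty<\infty$. For any data in $H$, the system
$$du_i=[\Delta(\Psi(u_i)-c)+f_i(u)]\,dt+\sigma_i(u_i)\,dW_i,\qquad i\le d,$$
with independent noises, has an admissible solution on some probability space.

(b) Let $u^n\ge0$ be admissible, with $u^n_0=0$ and
$$du^n=[\Delta\Psi(u^n)+f^n]\,dt+\sigma^n(u^n)\,dW^n.$$
Suppose that $f^n\le1$ and that the $\sigma^n$ satisfy (G) uniformly. Then $E\iint((u^n)^{m+1}+|f^n|)\le C$, and the laws of $u^n$ are tight in $L^1(Q)$.

*Proof.* In (a), project the equation and the noises onto $e_1,\dots,e_n$. The resulting SDE has continuous coefficients, so it has a weak solution up to explosion. Let $u^n$ be a component and $f^n$ its forcing. We treat both sequences together. The functionals below are diagonal in $(e_k)$, so the projections only decrease their Itô corrections.

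Formula (4) for $\|\cdot\|_H^2$ excludes explosion and gives
$$E\sup_t\|u^n_t\|_H^2+E\iint|u^n|^{m+1}\le C.\tag{5}$$
In (b) this uses only $f^n\le1$, because $(-\Delta)^{-1}u^n\ge0$. Also in (b), testing with smooth concave functions that vanish on $\partial I$ and increase to $1$ gives $E\iint f^n\ge0$. Hence $E\iint|f^n|\le2T$.

Extend functions oddly and $2$-periodically, and put $\nabla_hu=u(\cdot+h)-u$. Let
$$\Phi_h(u)=\sum_k\alpha_k\langle u,e_k\rangle^2,\qquad \alpha_k=\frac{2-2\cos\pi kh}{(\pi k)^2},\qquad\sum_k\alpha_k\le Ch.$$
Its derivative $p$ satisfies $p''=2(\nabla_hu+\nabla_{-h}u)$ and
$$\|p\|_\infty\le C\sqrt h\,\|u\|_H,\qquad\Big|\int p''\Big|\le C\sqrt h\,\|u\|_2,\qquad\int\Psi(u)p''\le-C^{-1}\|\nabla_hu\|_{m+1}^{m+1}.$$
Let $\tau_R\le T$ be the first time that $\|u^n\|_H\ge R$. Then (4) gives
$$E\int_0^{\tau_R}\|\nabla_hu^n\|_{m+1}^{m+1}dt\le C\Phi_h(u_0)+C(1+R)\sqrt h.$$
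Together with (5), this shows that $\sup_nE\iint|\nabla_hu^n|\to0$ as $h\to0$. So $u^n$ is approximated in $L^1(\Omega\times Q)$ by its Fejér means, uniformly in $n$.

Each Fourier coefficient is the sum of a process of bounded expected variation and an $L^2$-bounded martingale. It is therefore tight in $L^1(0,T)$. Tightness in $L^1(Q)$ follows.

By Skorokhod's theorem and (5), we may assume along a subsequence that the noises converge a.s. and that $u^n\to u$ in $L^q(\Omega\times Q)$ for all $q<m+1$. Then $\Psi(u^n)$ converges in $L^1$, and in (a) the noise coefficients converge in $L^2$ by (G). Independence of future noise increments from the past is preserved. The stochastic integrals converge by [DGT, Lemma 2.1], which proves (a). ∎

## 3. A constrained resolvent functional

Fix $a\in\mathbb R^n$, numbers $\lambda_k,\ell_k>0$, and a closed ball $K\subset\mathbb R^n$ that contains $0$, with centre $q^\circ$ and radius $R>0$. Define
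$$\mathcal E(q)=\sum_{k=1}^n\lambda_k\int(q_k'^2+\ell_k^{-2}q_k^2),\qquad F(w)=\max_{q\in H_0^1(I;K)}\Big\{\langle w,a\cdot q\rangle-\tfrac12\mathcal E(q)\Big\}.$$
Without the constraint, $F$ would be a weighted sum of the forms $\langle w,(\ell_k^{-2}-\Delta)^{-1}w\rangle$. Write $q$ for the unique maximizer and $p=a\cdot q$.

**Lemma 2.** If $w\in L^{m+1}(I)$, then $q\in W^{2,m+1}$. There is a function $0\le\mu\in L^{m+1}$, vanishing off $\{q\in\partial K\}$, such that
$$\lambda_k(\ell_k^{-2}q_k-q_k'')=a_kw-\mu\,(q_k-q_k^\circ).\tag{6}$$
Let $\mathcal H$ be the Hilbert space of $h\in H_0^1(I;\mathbb R^n)$ with $(q-q^\circ)\cdot h=0$ on $\operatorname{supp}\mu$, normed by $\|h\|_{\mathcal H}^2=\mathcal E(h)+\int\mu|h|^2$. Put
$$G(x)=\sup\{(a\cdot h(x))^2:\|h\|_{\mathcal H}\le1\}.$$
Then every admissible process (3) satisfies
$$EF(w_t)\le F(w_0)+E\int_0^t\!\!\int\big(zp''+fp+\tfrac12\tilde G\,\Sigma^2\big),\tag{7}$$
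where $\tilde G$ is jointly measurable and $0\le\tilde G\le G$.

*Proof.* We penalize, as in [BS]. Let $J(q)=\operatorname{dist}(q,K)^4$, which is convex and $C^3$. Put
$$F_N(w)=\max_{q\in H_0^1(I;\mathbb R^n)}\Big\{\langle w,a\cdot q\rangle-\tfrac12\mathcal E(q)-N\int J(q)\Big\},$$
with maximizer $q^N$. Then $\|q^N\|_{H^1}\le C\|w\|_H$, $F_N\downarrow F$, and $q^N\to q$ uniformly. Since $J$ is radial about $q^\circ$, we have $N\nabla J(q^N)=\mu_N(q^N-q^\circ)$ with $\mu_N\ge0$. Equation (6) holds for $(q^N,\mu_N)$.

The field $|\nabla J|^{m-1}\nabla J$ vanishes at $0$ and is the gradient of a convex function. Hence
$$\int (q^N)''\cdot(|\nabla J|^{m-1}\nabla J)(q^N)\le0.$$
Substitute for $(q^N)''$ from (6) and use Hölder's inequality. This gives, uniformly in $N$,
$$\|\mu_N\|_{m+1}+\|(q^N)''\|_{m+1}\le C\|w\|_{m+1}.\tag{8}$$
Weak limits now give (6). The whole sequence $\mu_N$ converges weakly, because (6) determines $\mu$.

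By the implicit function theorem and (8), $F_N$ satisfies the hypotheses of (4). Its derivative is $a\cdot q^N$, and
$$G_N(x):=D^2F_N(w)[\delta_x,\delta_x]=\sup\Big\{(a\cdot h(x))^2:\mathcal E(h)+N\int D^2J(q^N)[h,h]\le1\Big\}\le C.$$
Where $q^N\notin K$, direct computation gives
$$ND^2J(q^N)[h,h]\ge\mu_N|h|^2+\frac{R\,\mu_N}{\operatorname{dist}(q^N,K)}\Big(\frac{q^N-q^\circ}{|q^N-q^\circ|}\cdot h\Big)^2.$$
Fix $x$, and let $h_N$ attain the supremum. Every subsequence has a further subsequence converging uniformly, and weakly in $H^1$, to some $h$. Since $\operatorname{dist}(q^N,K)\to0$ uniformly, the last display gives $\int\mu\,((q-q^\circ)\cdot h)^2=0$ and $\|h\|_{\mathcal H}\le1$. Thus $\tilde G:=\limsup G_N\le G$.

Take expectations in (4) for $F_N$ and let $N\to\infty$. The drift terms converge by (8) and dominated convergence. The reverse Fatou lemma bounds the last term. ∎

We shall use the elementary inequality
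$$h(x)^2\le\frac\ell2\int(h'^2+\ell^{-2}h^2),\qquad h\in H_0^1(I).\tag{9}$$

**The scalar case.** Take $n=1$, $a=1$, $K=[0,1]$ and $\lambda=\delta\ell^2$, and call the functional $F_{\delta,\ell}$. It is nonnegative, and it vanishes when $w\le0$. Also $F_{\delta,\ell}(w)\to\|w^+\|_1$ as $\delta\to0$ with $\ell$ bounded.

Let $\mathcal N=\{\mu=0\}$. Almost everywhere off $\mathcal N$ we have $p''=G=0$, and (6) shows that
$$\text{either }(p=0,\ w<0)\quad\text{or}\quad(p=1,\ w>\delta).\tag{10}$$
Moreover $\int p''=p'(1)-p'(0)\le0$. So if $w_0\le0$, then (7) and (9) give, for every constant $c\ge0$,
$$EF_{\delta,\ell}(w_t)\le E\int_0^t\!\!\int\Big[fp+1_{\mathcal N}\Big(\frac{(p-w/\delta)(z-c)}{\ell^2}+\frac{\Sigma^2}{4\delta\ell}\Big)\Big].\tag{11}$$

## 4. Proof of Theorem 1

Let $u,v$ be solutions with the same noise. Put $w=u-v$, $z=\Psi(u)-\Psi(v)$ and $\Sigma=\sigma(u)-\sigma(v)$.

**Parameters.** Define $\kappa>0$ by $2+\kappa=1/(1-\vartheta)$. Fix $s$ with $\frac{2+\kappa}{1+\kappa}<s<2$. Then fix $n\ge2$ with $\kappa2^n/100\ge s^{n-1}$. For small $\varepsilon>0$, let $K$ be the unit ball and set
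$$a_1=1,\qquad a_2=\varepsilon^{\kappa/10},\qquad a_{k+1}=a_k^2\quad(k\ge2),$$
$$\Theta_k=\varepsilon^{-s^{k-1}},\qquad\lambda_k=a_k^2/\Theta_k,\qquad\ell_k=\lambda_k^{1/5}.$$
Then $\ell_k\le\ell_1=\varepsilon^{1/5}$. The choice of $n$ gives $\Theta_n\ell_n\le\Theta_na_n^{2/5}\le1$. Constants below do not depend on $\varepsilon$.

For $w\in L^1$ we have $F(w)\le|a|\,\|w\|_1$. Testing with $q=(q_1,0,\dots,0)$ then shows that $F(w)\to\|w\|_1$ as $\varepsilon\to0$.

We bound the integrand of (7) at fixed $(\omega,t)$. It vanishes where $w=0$, so we work on $\{w\neq0\}$.

**Step 1: dissipation.** Put
$$b=a-\frac\mu w\,q,\qquad\mathcal D=\sum_k\frac{b_k^2}{\lambda_k}.$$
Equation (6) reads $q_k''=\ell_k^{-2}q_k-wb_k/\lambda_k$. Almost everywhere on $\{|q|=1\}$ we have $q\cdot q''=-|q'|^2\le0$. Since $z/w\ge0$,
$$zp''\le z\,b\cdot q''=\frac zw\sum_k\Big(\frac{q_kwb_k}{\ell_k^2}-\frac{w^2b_k^2}{\lambda_k}\Big)\le\frac{n\ell_1}2\,\frac zw-\frac12\mathcal D\,wz.\tag{12}$$
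The last step uses Young's inequality and $\lambda_k\ell_k^{-4}=\ell_k$.

For $h\in\mathcal H$ we have $a\cdot h=b\cdot h$. By (9),
$$G\le\sum_k\frac{b_k^2\ell_k}{\lambda_k}\le\ell_1\mathcal D.\tag{13}$$
Put $g=G/\mathcal D\le\ell_1$, with $g=0$ if $\mathcal D=0$. When $L\ell_1\le1/2$, hypothesis (H$_\vartheta$) gives
$$G\Sigma^2-\mathcal Dwz\le\mathcal D|w|\big(Lg|z|^\vartheta-\tfrac12|z|\big)\le C|w|\,G\,g^{1+\kappa}.\tag{14}$$

**Step 2: the level of a point.** Let $j=j(x)$ be the largest index in $\{2,\dots,n\}$ with $\mu\le a_j|w|/2$. Set $j=1$ if there is none.

If $j\ge2$, then $|b_k-a_k|\le a_j/2$ for all $k$. Therefore
$$\mathcal D\ge\Theta_j/4,\qquad\sum_{k<j}b_k^2/\lambda_k\le C\Theta_{j-1},\qquad|b_k|\le2a_j\quad(k\ge j).\tag{15}$$
If $j<n$, then $\mu>a_{j+1}|w|/2$. Therefore
$$a_j^2|w|\le2\mu/a_2.\tag{16}$$

**Step 3: a dimension count.** For $d\in\{1,\frac12,\frac14,\dots\}$, let $\mathcal H_d\subset\mathcal H$ consist of the functions that vanish on $d\mathbb Z\cap I$. Its codimension is at most $n/d$. Take an orthonormal basis $(h^i)$ of $\mathcal H_d^\perp$ and put $S_d=\sum_i|h^i|^2$. By the definition of the norm,
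$$\int\mu S_d\le n/d.\tag{17}$$

Now $G(x)$ is the squared norm of the functional $h\mapsto a\cdot h(x)=b\cdot h(x)$. We bound it on the two subspaces.

- On $\mathcal H_d$ the squared norm is at most $d\mathcal D$, because $h_k(x)^2\le d\int h_k'^2$.
- On $\mathcal H_d^\perp$ it is at most $|a|^2S_d$. We use this when $j=1$.
- When $j\ge2$, split $b\cdot h$ into the terms with $k<j$ and those with $k\ge j$. By (9) and (15), the squared norm on $\mathcal H_d^\perp$ is at most $C\Theta_{j-1}+Ca_j^2S_d$.

So, with $\Theta_0=0$,
$$G\le d\mathcal D+C\Theta_{j-1}+Ca_j^2S_d.$$
At a point where $g>0$, choose $d$ with $2d\le g<4d$. Then $d\mathcal D\le G/2$, and this term can be absorbed. If $j=n$, then (13), (15) and $\Theta_n\ell_n\le1$ give $G\le C\Theta_{n-1}$ directly. Thus one of two cases holds.

*Case (i): $j\ge2$ and $G\le C\Theta_{j-1}$.* By (15),
$$Gg^{1+\kappa}\le C\,\Theta_{j-1}^{2+\kappa}\,\Theta_j^{-1-\kappa}\le C\varepsilon^{c_0},\qquad c_0=s(1+\kappa)-2-\kappa>0.$$

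*Case (ii): $j<n$ and $G\le Ca_j^2S_d$.* By (16),
$$|w|Gg^{1+\kappa}\le Ca_2^{-1}d^{1+\kappa}\mu S_d.$$

Sum the second bound over dyadic $d\le\ell_1$ and use (17). This gives
$$\int|w|Gg^{1+\kappa}\le C\varepsilon^{c_0}\|w\|_1+Ca_2^{-1}\ell_1^\kappa=C\varepsilon^{c_0}\|w\|_1+C\varepsilon^{\kappa/10}.$$

**Conclusion.** By (2), $z/w$ is integrable on $\Omega\times Q$. So (7), (12), (14) and the last display give
$$EF(w_t)\le|a|\,\|w_0\|_1+o(1)\qquad(\varepsilon\to0).$$
Fatou's lemma yields the $L^1$ contraction, and hence pathwise uniqueness. Lemma 1(a) and the Yamada–Watanabe principle give strong existence. ∎

## 5. Proof of Theorem 2

We construct a process that stays quantitatively away from zero, dominates every solution, and carries little extra mass. Fix $\epsilon\in(0,1)$. For a bounded continuous function $B\ge\epsilon$, Lemma 1(a) gives a solution of
$$dv=[\Delta(\Psi(v)-\epsilon^m)+B(v)]\,dt+\sigma(v)\,dW,\qquad v_0=u_0+\epsilon.$$

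**Step 1: $B$ can be chosen so that**
$$v>0\ \text{a.e.},\qquad E\iint v^{1-m}<\infty,\qquad E\iint B(v)\le(T+1)\epsilon.\tag{18}$$

We use a level-set iteration of De Giorgi type. Put $A(r)=E\iint1_{\{v\le r\}}$. Let $\delta\le\epsilon$ and $\eta\le1/(2L)$. Apply (11) to $w=\delta-v$, with $\ell=\eta\delta^{m/2}$ and $c=\epsilon^m-\delta^m$. The hypotheses give $\sigma(r)^2\le L(|r|^{1+m/2}+|r|^{m+1})$. Writing $y=v/\delta$, we obtain $0\le E\iint\mathcal J$, where
$$\mathcal J=-\eta^2Bp+1_{\mathcal N}\Big[(p-1+y)(1-\Psi(y))+\frac{L\eta}4\big(|y|^{1+m/2}+|y|^{m+1}\big)\Big].$$
By (10), off $\mathcal N$ either $p=0$ and $y>1$, or $p=1$ and $y<0$. It follows that
$$\mathcal J\le\begin{cases}-\eta^2Bp-(1-p),&y\le0,\\-\eta^2Bp+(p-1+y)(1-y^m)+L\eta y/2,&0\le y\le1,\\2^mL\eta,&1\le y\le2,\\0,&y\ge2.\end{cases}$$

First take $\eta=1/(2L)$ and put $\epsilon'=\eta^2\epsilon$. For $y\le1$ we get $\mathcal J\le-\epsilon'+3y^+$. Hence
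$$\tfrac{\epsilon'}2A(\epsilon'\delta/6)\le C\big(A(2\delta)-A(\epsilon'\delta/6)\big)\qquad(\delta\le\epsilon).$$
Iterating shows that $A(r)\to0$ as $r\to0$, uniformly over all $B\ge\epsilon$ and all corresponding solutions $v$.

Next take $\eta=8^{-m-1}/L$ and
$$B(v)=\epsilon+\eta^{-2}\min\big(1,(2-v/r_0)^+\big).$$
By the uniformity just proved, we can choose $r_0\le\epsilon$ so that $\eta^{-2}A(2r_0)\le\epsilon$. This gives the last bound in (18).

For $\delta\le r_0$ we have $\eta^2B\ge1$ on $\{y\le1\}$. So $\mathcal J\le-1$ for $y\le0$, and
$$\mathcal J\le-(1-y)(1-y^m)+L\eta/2\qquad(0\le y\le1).$$
In particular $\mathcal J\le-1/8$ for $y\le1/2$. Therefore
$$A(\delta/2)\le2^{m+3}L\eta\,A(2\delta)=4^{-m}A(2\delta).$$
Thus $A(r)=O(r^m)$, which completes the proof of (18).

**Step 2: comparison.** Let $u$ solve (1) with the same noise as $v$. Put $w=u-v$ and $z=\Psi(u)-\Psi(v)$. The drift of $w$ is $\Delta(z+\epsilon^m)-B(v)$. Apply (11) with $c=\epsilon^m$ and $\ell^2=\delta\le L^{-2}$. By (H$_{1/2}$), the integrand is at most
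$$\frac{|z|}\delta\Big(1-\frac{|w|}{2\delta}\Big)^++\frac{|w|}{4\delta^2}\big(L\sqrt{\delta|z|}-|z|\big)^+\le2\frac zw1_{\{0<|w|\le2\delta\}}+L^4\frac wz1_{\{0<|z|\le L^2\delta\}}.$$
By (2) and (18), both $z/w$ and $w/z\le Cv^{1-m}$ are integrable. Letting $\delta\to0$, dominated convergence gives $u\le v$.

**Step 3: conclusion.** Test the equation for $v-u$ with $e_1$. Since $\Psi(v)\ge\Psi(u)$, the last bound in (18) gives $E\langle v_t-u_t,e_1\rangle\le C\epsilon$.

Given two solutions $u,u'$ with the same noise and datum, realize them and $v$ on one space with a common noise. Then $|u-u'|\le(v-u)+(v-u')$ and $u^-\le v-u$. Letting $\epsilon\to0$ gives $u=u'\ge0$. Strong existence follows as in Theorem 1. ∎

## 6. Proof of Theorem 3

We feed two nonnegative species at equal rates and let them annihilate. Both effects cancel in their difference. We show that the mass fed in cannot all be annihilated.

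By increasing $\gamma$, we may assume $1/2<\gamma<(m+2)/4$. The upper bound is exactly the condition that allows us to choose $\alpha$ with
$$1+\frac2m<\alpha<\frac{2\gamma}{2\gamma-1}.\tag{19}$$
Fix $0<\kappa<\min(1,\alpha-1)$ with $m\alpha-m-2\ge(m+1)\kappa$. In this section,
$$\ell_k=2^{-k},\qquad s_k=\ell_k^{\kappa/(2m)},\qquad J=[\tfrac14,\tfrac34],\qquad J'=[\tfrac38,\tfrac58].$$
Fix $\theta\in C_c^\infty(I)$ with $0\le\theta\le1$ and $\theta=1$ on $[\frac18,\frac78]$. Define
$$V_k(u)(x)=\int\theta(y)\,(\ell_k^2+|x-y|^2)^{-\alpha/2}u^+(y)\,dy.$$
These potentials satisfy
$$V_k\le V_{k+1}\le2^\alpha V_k,\qquad V_k(x)\le(1+|x-y|/\ell_k)^\alpha V_k(y).\tag{20}$$

### Step 1: construction

For each $n\ge3$, Lemma 1(a) gives a solution of
$$du_i=[\Delta\Psi(u_i)+\chi-\mathcal K]\,dt+\sigma_i(u_i)\,dW_i,\qquad u_i(0)=0,\qquad i=1,2,$$
with independent noises and the following coefficients:
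$$\sigma_1(r)=\sigma\big((r-\ell_n^\alpha)^+\big),\qquad\sigma_2(r)=\sigma\big(-(r-\ell_n^\alpha)^+\big),$$
$$\chi=\big(1-V_n(u_1)-V_n(u_2)\big)^+,\qquad\mathcal K=n\,\varrho\,\min(u_1^+,u_2^+,1).$$
Here $\varrho=1$ off $J'$ and $\varrho=\min(1,(\xi_n-1)^+)$ on $J'$, where
$$\xi_k=s_k\min_iV_k(u_i).$$
We suppress the index $n$. Constants do not depend on it unless marked.

*Positivity.* Apply (11) to $w=-u_i$ with $c=0$. We have $\Sigma^2\le C_n|w|^{m+1}$, and (10) gives $fp\le n|w|1_{\mathcal N}$. Fix $\ell\le2/C_n$. The integrand is then at most
$$\sup_{r\ge0}\Big(nr+\frac{r^m}{\ell^2}-\frac{r^{m+1}}{2\delta\ell^2}\Big),$$
which tends to $0$ with $\delta$. Hence $u_i\ge0$, and Lemma 1(b) applies.

*Segregation.* Since $E\iint\mathcal K\le C$, we have $\varrho\min(u_1,u_2,1)\to0$ in $L^1$. The set $\{\varrho<1\}$ lies in the union of the two sets $\{x\in J':s_nV_n(u_i)\le2\}$. Cover the $i$th set by $O(1/\ell_n)$ intervals of radius $\ell_n$ centred in it. The integral of $u_i$ over that set is then at most $C\ell_n^{\alpha-1}/s_n\to0$. So $\min(u_1,u_2)\to0$ in measure.

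*The limit.* As in the proof of Lemma 1, pass to a subsequential limit $(\bar u_1,\bar u_2,\bar W_1,\bar W_2)$. Then $\bar u_1\bar u_2=0$. The terms $\chi-\mathcal K$ cancel in the equation for $u_1-u_2$. Thus $u=\bar u_1-\bar u_2$ solves (1) with $u_0=0$, driven by the white noise
$$dW=1_{\{u\ge0\}}d\bar W_1-1_{\{u<0\}}d\bar W_2.$$

Suppose, for a contradiction, that $u=0$ a.s. Then, along the subsequence,
$$E\iint\big(u_i+u_i^m+\sigma_i(u_i)^2\big)\to0.\tag{21}$$

### Step 2: a local functional

Fix $x\in J$, $3\le k\le n$ and $s\in(0,1]$. As functions of $y\in I$, put
$$r=(\ell_k^2+|x-y|^2)^{1/2},\qquad\phi=s\theta r^{-\alpha},\qquad\psi=\tfrac\kappa2r^{\kappa-1}.$$
Then $r\le1$ and $\int\psi\le1$. Define
$$X=\langle u_i,\phi\rangle=sV_k(u_i)(x),\qquad Y(y)=\int_y^1u_i\phi,\qquad Z=X+\int\psi Y^2.$$
The functional $Z$ is a continuous quadratic polynomial on $H$, with derivative $P=\phi\,(1+2\int_0^y\psi Y)$. Since $u_i\ge0$,
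$$X\le Z\le X+X^2,\qquad\phi\le P\le(1+2X)\phi,\qquad\tfrac12D^2Z[\delta_y,\delta_y]\le\phi^2.$$
Differentiating twice,
$$P''=\phi''\Big(1+2\int_0^y\psi Y\Big)+(4\phi'\psi+2\phi\psi')Y-2\psi\phi^2u_i.$$

Put $R=2(4^\alpha+16^\alpha)$. If $Z\le R$, then $P''\le Csr^{-\alpha-2}-2\psi\phi^2u_i$. For $|y-x|\le1/8$, Young's inequality gives
$$Csr^{-\alpha-2}u_i^m\le\psi\phi^2u_i^{m+1}+C's^{1-m}r^{-\alpha+m\alpha-m-2-m\kappa}.$$
The last exponent is at least $\kappa-\alpha$; this is where the lower bound in (19) is used. For $|y-x|>1/8$, the left side is at most $Cu_i^m$.

Define $g$ by $g(0)=0$ and $g'(\rho)=e^{-4\rho}((1-\rho/R)^+)^2$, so that $g''\le-4g'$. Put $U=g(Z)$. Then $0\le U\le2\min(1,X)$, and $g'(Z)\ge c>0$ whenever $X\le4^\alpha$. By (4), the drift of $U$ is at most
$$g'(Z)\int\Big[P(\chi-\mathcal K)-\phi^2\big(\psi u_i^{m+1}+\sigma_i(u_i)^2\big)\Big]+Cs^{1-m}\ell_k^{1-\alpha+\kappa}\Big(1+\int u_i^m\Big).\tag{22}$$

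### Step 3: the feeding stays on

We show that $\chi\to1$ in measure on $\Omega\times(0,T)\times J$.

Take $s=1$. Since $U\ge0$, $U(0)=0$ and $\int\phi\le C\ell_k^{1-\alpha}$, estimate (22) gives
$$E\int_0^Tg'(Z)\int\phi^2\big(u_i^{m+1}+\sigma_i(u_i)^2\big)\,dt\le C\ell_k^{1-\alpha}.\tag{23}$$
For $k\ge0$ put
$$M_k=\ell_k^{-\alpha}\int_{|y-x|\le\ell_k}\theta u_i,\qquad S_k=\sum_{j=0}^kM_j.$$
Then $V_k(u_i)(x)\le2^\alpha S_k$. So on $\{S_{k-1}\le1\}$, (20) gives $X\le4^\alpha$, and hence $g'(Z)\ge c$.

The lower bound on $\sigma$ implies
$$\rho^{2\gamma}\le C\big(\sigma_i(\rho)^2+\rho^{m+1}+\ell_n^\alpha\big)\qquad(\rho\ge0).$$
Therefore, for $3\le k\le n$, (23) yields
$$E\int_0^T1_{\{S_{k-1}\le1\}}\frac1{\ell_k}\int_{|y-x|\le\ell_k}u_i^{2\gamma}\,dy\,dt\le C\ell_k^\alpha.$$
By Hölder's inequality,
$$E\int_0^TM_k1_{\{S_{k-1}\le1\}}dt\le C\ell_k^{1-\alpha+\alpha/(2\gamma)}.$$
The upper bound in (19) makes this exponent positive, so the right side is summable in $k$. For every $k_1\ge3$,
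$$\min(S_n,1)\le S_{k_1}+\sum_{k_1<k\le n}M_k1_{\{S_{k-1}\le1\}}.$$
Let $n\to\infty$ using (21), and then let $k_1\to\infty$. We find that $S_n\to0$ in measure for $i=1,2$. This proves the claim.

### Step 4: the annihilation is small

Now take $s=s_k$, and write $U^i,Z^i,P^i,X^i$ for the quantities belonging to $u_i$. The noises are independent, so the product $U^1U^2\ge0$ has no covariation term.

Fix $k_0\ge3$ and take $n>k_0$. Apply (22) to each factor of the product. Multiply by $\ell_k^{\alpha-1}/s_k$, integrate over $x\in J$, and sum over $k_0\le k\le n$. Since $s_k^{-m}\ell_k^\kappa=\ell_k^{\kappa/2}$, this gives
$$E\iint\Gamma\mathcal K\le E\iint\Gamma\chi+C\sum_{k\ge k_0}\ell_k^{\kappa/2},\tag{24}$$
where
$$\Gamma(y)=\sum_{k=k_0}^n\frac{\ell_k^{\alpha-1}}{s_k}\int_J\big[U^2g'(Z^1)P^1(y)+U^1g'(Z^2)P^2(y)\big]dx\ge0.$$

*$\Gamma$ is small where mass is fed in.* If $\chi(y)>0$, then $V_k(u_i)(y)\le1$ for all $k\le n$. By (20), $X^i\le s_k\rho^\alpha$ with $\rho=1+|x-y|/\ell_k$. Hence
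$$\Gamma(y)\le C\sum_{k\ge k_0}\int_1^\infty\min(1,s_k\rho^\alpha)\rho^{-\alpha}d\rho\le C\sum_{k\ge k_0}s_k^{1-1/\alpha}.$$

*$\Gamma$ is bounded below where mass is annihilated.* Put
$$\tau=T\wedge\inf\{t:\langle u_1(t),\theta\rangle\ge\ell_{k_0}^\alpha\}.$$
Let $t<\tau$, $y\in J'$ and $\mathcal K(y)>0$. Then $\xi_{k_0}(y)<1<\xi_n(y)$. Let $k>k_0$ be the first index with $\xi_k(y)\ge1$. By (20), $\xi_k(y)\le2^\alpha$.

For $|x-y|\le\ell_k$, both $X^1$ and $X^2$ are then at least $2^{-\alpha}$, and one of them is at most $4^\alpha$. So the $k$th term alone gives $\Gamma(y)\ge c>0$, with $c$ independent of $k_0$ and $n$.

Inserting these two bounds in (24), we obtain
$$E\int_0^\tau\!\!\int_{J'}\mathcal K\le\epsilon(k_0)\quad\text{for all }n>k_0,\qquad\text{where }\epsilon(k_0)\to0\text{ as }k_0\to\infty.\tag{25}$$

### Step 5: mass balance

Fix a nonzero smooth $\zeta$ supported in $J'$, with $0\le\zeta\le1$. Choose $k_0$ so that $\epsilon(k_0)<T\int\zeta$.

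Apply Itô's formula to $\langle u_1,\theta\rangle^2$ up to time $\tau$. By (21),
$$E\langle u_1(\tau),\theta\rangle^2\le C\,E\iint\big(u_1+u_1^m+\sigma_1(u_1)^2\big)\to0.$$
Thus $P(\tau<T)\to0$ and $E\langle u_1(\tau),\zeta\rangle\to0$. Testing the equation for $u_1$ with $\zeta$ gives
$$E\int_0^\tau\langle\mathcal K,\zeta\rangle dt=E\int_0^\tau\big(\langle\chi,\zeta\rangle+\langle u_1^m,\zeta''\rangle\big)dt-E\langle u_1(\tau),\zeta\rangle.$$
By Step 3 and (21), the right side tends to $T\int\zeta$. This contradicts (25).

So $u$ is nonzero with positive probability. The zero process also solves (1), so both forms of uniqueness fail. ∎
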